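# Exact asymptotic minimax risk under sparsity for stochastic block models and smooth graphons

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimax risk for estimating the edge probabilities of a random graph has been known only up to constant factors. Here its leading term is determined. For a dense graph with $n$ vertices and $k\to\infty$ blocks, where $k^2=o(n\log n)$, the risk is asymptotic to $(\log k)/n$. For edge probabilities bounded by $\rho$ an explicit formula is given which holds at every level of sparsity. It shows that the data improve on a constant guess precisely when $n\rho$ exceeds $4\log_2 k$.

The second part deals with smooth graphons. In the dense case the minimax risk is asymptotic to $d\log n/(2\alpha n)$ for latent dimension $d$ and Hölder smoothness $\alpha\ge d$. For analytic graphons on the unit square it is asymptotic to $(\log\log n)/n$, which is also a new rate. Both values equal the largest risk of a Bayes oracle that knows the graphon, and a single estimator attains them without knowing the smoothness.

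## 1 Introduction

Many statistical models for networks assume that edges appear independently, with probabilities that depend on unobserved labels of the vertices. Finitely many labels give the stochastic block model, and continuous labels give the graphon model. Estimating the edge probabilities from one observed graph is a basic problem in this area (see [5], [28] or the survey [10]).

Gao, Lu and Zhou [9] found the minimax rates under mean squared error. For $k$ blocks the rate is $k^2/n^2+(\log k)/n$. For an $\alpha$-Hölder graphon on the unit square it is $n^{-2\alpha/(\alpha+1)}$ if $\alpha<1$, and $(\log n)/n$ for all $\alpha\ge1$. Klopp, Tsybakov and Verzelen [13] and Gao et al. [8] treated sparse graphs with edge probabilities at most $\rho$, where the block model rate is $\min\{\rho(k^2/n^2+(\log k)/n),\rho^2\}$. McMillan and Smith [17] studied when nontrivial estimation is possible at all. For analytic graphons on the unit square, Xu [30] obtained an upper bound of order $\rho\log(n\rho)/n$.

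All these results leave constant factors undetermined. Exact constants are available for sparse normal means [6] and for sparse regression [12]. To our knowledge none has been found for the network problems above. In particular, the rates do not show whether Hölder smoothness beyond $\alpha=1$ is of any use.

Our lower bounds have a parallel in the analysis of sparse multiple testing by Frommlet, Chakrabarti, Murawska and Bogdan [7]. They study signals on the verge of detectability, whose log-likelihood ratios are comparable to the log prior odds against them. For general effect size distributions the Bayes oracle misses the signals below this level, and to first order these misses make up its whole risk. Rules which adapt to the unknown odds can then match the oracle. In a network, each vertex poses a problem of this kind, since one out of $k$ possible labels is true. We place every vertex just below the verge of detectability and choose the effect size distribution which hides the largest squared error there.

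In the first part of the paper this gives the minimax risk of the block model for every $\rho$, whenever $k\to\infty$ and the term $(\log k)/n$ dominates. We also find the constant when $k^2/n^2$ dominates and the expected edge counts of the blocks diverge. In the second part we turn to graphons. Smoothness limits the number of labels that can be confused with each other, and the logarithm of this number determines the risk.

Several tools come from elsewhere. The lower bounds use the change of measure behind strong converses in channel coding [29], [22]. Their conclusion is of the "nothing" type studied in [23] and [21]. The estimator is built from progressive mixtures [1], [4], [31]. It reveals the data in random order, as in the area theorem of coding theory [18], and it is localized repeatedly in the spirit of [14], [2] and [20]. Blockwise polynomial approximation was used for smooth tensors in [15].

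Section 2 treats block models and Section 3 smooth graphons. Section 4 lists the cases that remain open. The longer proofs are collected in the Appendix.

## 2 Minimax risk for stochastic block models

Let $\mathcal E$ be the set of the $N=n(n-1)/2$ pairs of vertices, and let $\|\cdot\|$ be the Euclidean norm on $\mathbb R^{\mathcal E}$. We observe independent variables $A_e\sim\mathrm{Bernoulli}(\theta_e)$, where $\theta\in[0,\rho]^{\mathcal E}$ and $\rho\in(0,1]$ is known. The dense case is $\rho=1$. Put
$$v=\max_{0\le p\le\rho}p(1-p),\qquad\text{so that}\qquad \rho/4\le v\le\rho .$$

Let $\mathcal B_k$ be the set of vectors with $\theta_{ij}=Q_{z_iz_j}$, where $z\in\{1,\dots,k\}^n$ and $Q$ is a real symmetric matrix. The minimax risk is
$$R(k,\rho)=\inf_{\hat\theta}\ \sup_{\theta\in\mathcal B_k\cap[0,\rho]^{\mathcal E}}\ \frac1N\,E\|\hat\theta-\theta\|^2 .$$
Since the loss is convex, allowing randomized estimators does not change it.

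If the labels $z_i$ are independent random variables, the *Bayes oracle* is the posterior mean computed from their laws and from $Q$. Let $R^B(k,\rho)$ be the supremum of its risk over these laws and over $Q$ with entries in $[0,\rho]$. Clearly $R^B\le R$.

Limits are taken as $n\to\infty$, and both $k\le n$ and $\rho$ may depend on $n$. We distinguish two regimes.

**Assumption (A):** $k\to\infty$ and $k^2=o(n\log n)$.

**Assumption (B):** $n\log n=o(k^2)$ and $k^2=o(\rho n^2)$.

Assumption (A) places no restriction on $\rho$. It implies $k^2=o(n\log k)$, as one sees by treating $k\le n^{1/4}$ and $k>n^{1/4}$ separately.

**Notation:** We write $a_n\sim b_n$ if $a_n/b_n\to1$. The Kullback–Leibler divergence between two Bernoulli laws is $\mathrm{kl}(p,q)$, and $\mathcal K(\theta,q)=\sum_e\mathrm{kl}(\theta_e,q_e)$. By Taylor's formula,
$$\mathrm{kl}(p,q)=\frac{(p-q)^2}{2t(1-t)}\quad\text{for some $t$ between $p$ and $q$.}\tag{1}$$
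Let $\psi(u,w)=u\log(u/w)-u+w$, which is nonnegative. For a random variable $U$ with values in $[0,1]$ let $\operatorname{Ent}U=E[U\log U]-EU\log EU$.

The risk will be expressed through
$$F(x)=\max\{\operatorname{Var}U:\ 0\le U\le1,\ \operatorname{Ent}U\le x\},\qquad x_n=\frac{2v\log k}{n\rho^2}.$$

**Lemma 2.1.** *Let $x_*=(\log2)/2$.*

*(a) $F$ is continuous, and $F(x)/x\to2$ as $x\to0$. Moreover $F(x)<1/4$ for $x<x_*$, and $F(x)=1/4$ for $x\ge x_*$.*

*(b) For $0<x<x_*$ there is a variable $U$ with two values $a\in(0,1)$ and $1$ such that $\operatorname{Ent}U=x$ and $\operatorname{Var}U=F(x)$.*

*(c) For $0<x<x_*$ there are $\lambda\in(0,2)$ and a continuous function $y$ on $(0,1]$ such that*
$$(u-y(w))^2\le F(x)+\lambda\,(\psi(u,w)-x)\qquad\text{for all }u\in[0,1],\ w\in(0,1].$$

See Appendix 5.1 for the proof.

**Remark 2.1.** The proof gives $F$ in parametric form. For $\lambda\in(0,2)$ let $a\in(0,\lambda/2)$ and $\mu\in(\lambda/2,1)$ solve
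$$(1-a)^2=\lambda(a-1-\log a),\qquad 2(\mu-a)=\lambda\log(\mu/a).$$
Then $F(x)=(1-\mu)(\mu-a)$ at $x=\frac{1-\mu}{1-a}\,a\log a-\mu\log\mu$.

The next lemma, stated for squared error, resembles the threshold principle of [7]. A signal whose expected log-likelihood ratio is below the log prior odds contributes its whole energy to the Bayes risk.

**Lemma 2.2.** *Consider a sequence of experiments in which $X$ has law $\pi$ and, given $X=x$, finitely many independent variables $A_j\sim\mathrm{Bernoulli}(p_j(x))$ are observed. Assume that for some $p_0$ all ratios $p_j(x)/p_0$ and $(1-p_j(x))/(1-p_0)$ stay in a fixed compact subset of $(0,\infty)$. Assume also that there are sets $\mathcal N(x)$, numbers $\kappa\to0$ and a fixed $\gamma>0$ such that, for all $x$,*
$$\pi(\mathcal N(x))\le\kappa,\qquad \sum_j\mathrm{kl}(p_j(x),p_0)\le(1-\gamma)\log(1/\kappa).$$
*Let $w(x)$ be vectors with $c\le\|w(x)\|^2\le2c$, and let $\langle w(x),w(x')\rangle\le\delta c$ for $x'\notin\mathcal N(x)$, where $\delta\ge0$. Then*
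$$E\|w(X)-E[w(X)\mid A]\|^2\ge(1-\delta-o(1))\,c .$$

Applying it at every vertex gives the lower bound.

**Theorem 2.1.** *If $k\to\infty$, then $R^B(k,\rho)\ge(1-o(1))\,\rho^2F(x_n)$.*

The lemma and the theorem are proved in Appendices 5.2 and 5.3.

**Definition:** An estimator is *asymptotically minimax* over a class if the ratio of its maximal risk to the minimax risk tends to one.

### 2.1 An oracle inequality with sharp constant

We say that $\Theta\subset\mathbb R^{\mathcal E}$ has *local entropy* $(H,D)$ if the following holds for all $R\ge\sqrt{n\rho}$ and $0<\eta\le1/2$. The intersection of $\Theta$ with any ball of radius $R$ can be covered by at most $e^H\eta^{-D}$ balls of radius $\eta R$.

Here $H$ plays the role of the log prior odds, and $D$ that of a dimension. The set $\mathcal B_k$ is a union of $k^n$ linear spaces of dimension at most $k^2$. By the volumetric covering bound it has local entropy $(n\log k,\,3k^2)$.

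For $0<\varepsilon\le1/12$ put $\theta^\varepsilon_e=(1-\varepsilon)\theta_e+\varepsilon\rho/2$. These numbers lie in $I=[\varepsilon\rho/2,\ \rho-\varepsilon\rho/2]$.

**Theorem 2.2.** *Let $\Theta_1,\dots,\Theta_M$ contain $0$ and have local entropies $(H_m,D_m)$. There is a randomized estimator $\hat q$ with values in $I^{\mathcal E}$ such that, for all $\theta\in[0,\rho]^{\mathcal E}$, all $m$ and all $g\in\Theta_m$,*
$$E\,\mathcal K(\theta^\varepsilon,\hat q)\le(1+7\varepsilon)\Big(H_m+2D_m\log\frac1\varepsilon+\log(2nM)\Big)+\frac{48\,\|\theta-g\|^2}{\varepsilon\rho}+n.\tag{2}$$

The estimator is constructed in Appendix 5.4. What matters is that the factor in front of $H_m$ is close to one. By (1), the estimator $\hat\theta_e=(\hat q_e-\varepsilon\rho/2)/(1-\varepsilon)$ satisfies
$$\frac1N\,E\|\hat\theta-\theta\|^2\le\frac{2v}{(1-\varepsilon)^2N}\,E\,\mathcal K(\theta^\varepsilon,\hat q).\tag{3}$$

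### 2.2 Minimax risk for a moderate number of blocks

**Theorem 2.3.** *Under Assumption (A), for every sequence $\rho\in(0,1]$,*
$$R(k,\rho)\sim R^B(k,\rho)\sim\rho^2\,F\!\left(\frac{2v\log k}{n\rho^2}\right).$$

**Proof.** In view of Theorem 2.1 it remains to bound $R$ from above. By passing to subsequences we may assume $x_n\to x\in[0,\infty]$. Fix $\varepsilon$ and apply Theorem 2.2 to the single set $\mathcal B_k$, with $g=\theta$. Uniformly in $\theta$,
$$E\,\mathcal K(\theta^\varepsilon,\hat q)\le(1+7\varepsilon+o(1))\,n\log k.\tag{4}$$

If $x=0$, then (3) gives $R\le(1+O(\varepsilon)+o(1))\,4v(\log k)/n$, and $4v(\log k)/n=2\rho^2x_n\sim\rho^2F(x_n)$. If $x\ge x_*$, the constant estimator $\rho/2$ has risk at most $\rho^2/4$.

Now let $0<x<x_*$. Then $\rho\to0$ and $v\sim\rho$, so $n\log k/(N\rho)\to x$. Note that
$$\mathrm{kl}(p,q)=\psi(p,q)+\psi(1-p,1-q)\ge\rho\,\psi(p/\rho,q/\rho).$$
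Lemma 2.1(c) and (4) therefore give
$$\frac1N\sum_eE\big(\theta_e^\varepsilon-\rho\,y(\hat q_e/\rho)\big)^2\le\rho^2\big(F(x)+7\varepsilon\lambda x+o(1)\big).$$
Inverting the map $\theta\mapsto\theta^\varepsilon$ multiplies this bound by $(1-\varepsilon)^{-2}$. Finally let $\varepsilon\to0$. $\square$

**Corollary 2.1.** *Let Assumption (A) hold.*

*(a) If $\log k=o(n\rho)$, then $R(k,\rho)\sim4v(\log k)/n$. In particular $R(k,1)\sim(\log k)/n$.*

*(b) The constant estimator $\rho/2$ is asymptotically minimax if and only if $\limsup n\rho/\log_2k\le4$.*

**Proof.** Use Lemma 2.1(a). The condition in (a) says that $x_n\to0$. The condition in (b) is equivalent to $\liminf x_n\ge x_*$, because either of the two forces $\rho\to0$ and $v\sim\rho$. $\square$

### 2.3 Minimax risk for a large number of blocks

Under Assumption (B) the unknown labels cost nothing to first order, and the risk comes from estimating $Q$.

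**Theorem 2.4.** *Under Assumption (B), $R(k,\rho)\sim vk^2/n^2$.*

Appendix 5.5 contains the proof.

## 3 Minimax risk in the context of smooth graphons

Now let $\theta_{ij}=\rho W(\xi_i,\xi_j)$. The positions $\xi_i\in[0,1]^d$ are unobserved, and $W$ is a symmetric function with values in $[0,1]$.

For a class $\mathcal W$ of such functions, let $R(\mathcal W,\rho)$ be the minimax risk over all $W\in\mathcal W$ and all positions. Let $R^B(\mathcal W,\rho)$ be the supremum over $W\in\mathcal W$ of the risk of the Bayes oracle that knows $W$, when the positions are independent and uniform. The minimax risk for uniform positions and unknown $W$ lies between $R^B$ and $R$, so our results cover it as well.

The lower bounds come from one family of graphons.

**Lemma 3.1.** *Fix $d$ and $0<\varepsilon<1/20$. Let $r\to\infty$ be integers with $\log r=o(n\rho)$. For large $n$ there is a symmetric trigonometric polynomial $W$ with values in $[0,1]$ and with the following properties, where $C=C(\varepsilon,d)$.*

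*(a) Its degree in each coordinate is at most $Cr$, and $\sup|W-w_0|\le C\sqrt{(\log r)/(n\rho)}$ for some $w_0\in(0,1-\varepsilon]$.*

*(b) The risk of its Bayes oracle is at least $(1-20\varepsilon-o(1))\,4dv(\log r)/n$.*

For the upper bounds we use two families of approximating sets. Each consists of the off-diagonal parts of certain symmetric $n\times n$ matrices $G$, all of whose entries lie in $[-2\rho,2\rho]$.

- For $\mathcal Q_{k,s}$ we require $G_{ij}=\varphi_i^TB_{z_iz_j}\varphi_j$, with $z\in\{1,\dots,k\}^n$, vectors $\varphi_i\in\mathbb R^s$ and $s\times s$ matrices $B_{ab}$.
- For $\mathcal P_r$ we require $G_{ij}=\rho P(\xi_i,\xi_j)$, with $\xi\in[0,1]^n$ and a symmetric polynomial $P$. The degree of $P$ in each variable is less than $r$, and $|P|\le2$ on $[0,1]^2$.

**Lemma 3.2.** *(a) The set $\mathcal Q_{k,s}$ has local entropy $(n\log k,\ 14sn+28s^2k^2)$.*

*(b) For an absolute constant $C$, the set $\mathcal P_r$ has local entropy*
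$$\Big(n\log r+\tfrac n2\log\log(er)+C(n+r^2\log n),\ \ 2n+6r^2\Big).$$

The two lemmas are proved in Appendices 5.6 and 5.7.

### 3.1 Hölder graphons

Fix $\alpha>0$, $d\ge1$ and $L>0$, and let $\ell=\lceil\alpha\rceil-1$. The class $\mathcal H(\alpha,d,L)$ consists of the $\ell$ times continuously differentiable graphons whose partial derivatives of order $\ell$ are Hölder continuous with exponent $\alpha-\ell$ and constant $L$.

**Assumption (C):** $n\rho\to\infty$ and $(n^2\rho)^{d/(\alpha+d)}=o(n\log(n\rho))$.

The second condition says that the usual nonparametric term is negligible. For $\alpha\ge d$ it follows from the first. For $\alpha<d$ it holds in sufficiently sparse graphs.

**Theorem 3.1.** *Let $\mathcal H=\mathcal H(\alpha,d,L)$. Under Assumption (C),*
$$R(\mathcal H,\rho)\sim R^B(\mathcal H,\rho)\sim\frac{2d}{\alpha}\cdot\frac{v\log(n\rho)}{n}.$$

**Proof.** For the lower bound take $r=\lfloor(n\rho)^{(1-\varepsilon)/(2\alpha)}\rfloor$ in Lemma 3.1. By Bernstein's inequality for trigonometric polynomials, the derivatives of $W-w_0$ of order $j$ are $O\big(r^j\sqrt{(\log r)/(n\rho)}\big)$. Interpolating between $j=\ell$ and $j=\ell+1$ shows that the Hölder constant is $O\big(r^\alpha\sqrt{(\log r)/(n\rho)}\big)=o(1)$. Thus $W\in\mathcal H$ for large $n$. Now let $\varepsilon\to0$ in Lemma 3.1(b).

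For the upper bound take
$$r=\Big\lceil\min\big\{(n\rho)^{1/(2\alpha)},\ (n^2\rho)^{1/(2\alpha+2d)}\big\}\Big\rceil$$
and divide $[0,1]^d$ into $k=r^d$ equal cubes. On each product of two cubes replace $W$ by its Taylor polynomial of degree $\ell$ at the centre. The result is symmetric, and the uniform error is $O(r^{-\alpha})$. For any positions and large $n$ this gives $g\in\mathcal Q_{k,s}$, where $s$ is the number of monomials of degree at most $\ell$ in $d$ variables.

Both $\|\theta-g\|^2/\rho=O(n^2\rho r^{-2\alpha})$ and the dimension in Lemma 3.2(a) are $O\big(n+(n^2\rho)^{d/(\alpha+d)}\big)$. For fixed $\varepsilon$, the right side of (2) is therefore at most
$$(1+7\varepsilon+o(1))\,\frac{d}{2\alpha}\,n\log(n\rho).$$
Apply (3) and let $\varepsilon\to0$. $\square$

**Remark 3.1.** For $\rho=1$, $d=1$ and $\alpha\ge1$, which is the setting of [9], the minimax risk is asymptotic to $\log n/(2\alpha n)$. Doubling the smoothness halves the risk, although the rate stays the same.

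### 3.2 Analytic graphons

Let $d=1$, $b>0$ and $L\ge1$. Let $\Omega$ be the set of complex numbers at distance less than $b$ from $[0,1]$. The class $\mathcal A(b,L)$ consists of the graphons which have a holomorphic extension to $\Omega^2$ bounded by $L$.

**Theorem 3.2.** *Let $\mathcal A=\mathcal A(b,L)$. If $n\rho\to\infty$, then*
$$R(\mathcal A,\rho)\sim R^B(\mathcal A,\rho)\sim\frac{4v\log\log(n\rho)}{n}.$$

**Proof.** Take $r=\lfloor c\log(n\rho)\rfloor$ in Lemma 3.1. Since $W-w_0$ is a trigonometric polynomial of degree $O(r)$, its modulus on $\Omega^2$ is at most $e^{O(r)}\sqrt{(\log r)/(n\rho)}$. This tends to zero if $c=c(\varepsilon,b)$ is small. Then $W\in\mathcal A$ for large $n$, and the lower bound follows from $\log r\sim\log\log(n\rho)$.

Conversely, let $W\in\mathcal A$. By Cauchy's formula its Chebyshev coefficients decay geometrically, uniformly over the class. Truncation gives a symmetric polynomial of degree less than $r$ in each variable, with uniform error $O(e^{-c'r})$. Take $r=\lceil\log(n\rho)/c'\rceil$. We obtain $g\in\mathcal P_r$ with $\|\theta-g\|^2/\rho=O(n)$. Lemma 3.2(b) gives $H\sim n\log\log(n\rho)$ and $D=O(n)$. Apply (2) and (3), and let $\varepsilon\to0$. $\square$

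### 3.3 Minimax estimation when the smoothness is unknown

**Theorem 3.3.** *Let $n\rho\to\infty$. There is an estimator, depending only on the data and on $\rho$, which is asymptotically minimax over each of the following classes:*

- *the block models with $k\to\infty$, $k\le\sqrt n$ and $\log k=o(n\rho)$;*
- *every class $\mathcal H(\alpha,d,L)$ with $\alpha\ge d$;*
- *every class $\mathcal A(b,L)$.*

**Proof.** Apply Theorem 2.2 to all sets $\mathcal B_k$, $\mathcal Q_{k,s}$ and $\mathcal P_r$ with $k,s,r\le n$, so that $\log M=O(\log n)$. For large $n$ take $\varepsilon=(\log\log(n\rho))^{-1/2}$, and use the estimator in (3).

For the graphon classes choose the sets as in the two preceding proofs. The terms of (2) other than $(1+7\varepsilon)H_m$ are then $O(n/\varepsilon)=o(n\log\log(n\rho))$. For block models with $k\le\sqrt n$ we have $k^2/\log k=O(n/\log n)$. Hence these terms are $O(n+k^2\log(1/\varepsilon))=o(n\log k)$. $\square$

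## 4 Discussion

Corollary 2.1(a) and Theorems 3.1 and 3.2 share one form. The risk is $4v(\log K)/n$, where $K$ is the number of labels that a vertex can have on the verge of detectability. On the logarithmic scale, $K$ equals $k$ for block models, $(n\rho)^{d/(2\alpha)}$ for Hölder graphons, and $\log(n\rho)$ for analytic graphons. In each case, knowing $Q$ or $W$ does not reduce the leading term of the worst-case risk. When $n\rho$ is of order $\log k$, the whole distribution of the effect sizes matters, and Lemma 2.1 identifies the least favourable one.

Some cases are not settled here. For block models these are the ones outside Assumptions (A) and (B), notably bounded $k$ and $k^2$ of exact order $n\log n$. For graphons they include Hölder classes outside Assumption (C) and analytic classes with $d>1$.

Our estimator averages over exponentially many candidates, so it serves as a benchmark and is not a practical method. The low-degree lower bounds of Luo and Gao [16] suggest that, for block models with many blocks, polynomial-time methods cannot attain even the minimax rate.

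## 5 Appendix

### 5.1 Proof of Lemma 2.1

For $0\le\lambda\le2$ put $f(u)=u^2-\lambda u\log u$ and
$$\phi(\lambda)=\max_U\,(\operatorname{Var}U-\lambda\operatorname{Ent}U)=\max_U\,\big(Ef(U)-f(EU)\big).$$
For $\lambda=0$ the unique maximizer is Bernoulli$(1/2)$, which has variance $1/4$ and $\operatorname{Ent}=x_*$. For $\lambda=2$ the function $f$ is strictly concave, so $\phi(2)=0$ and all maximizers are constant.

Let $0<\lambda<2$. Then $f$ is strictly concave on $[0,\lambda/2]$ and strictly convex on $[\lambda/2,1]$. On $(0,\lambda/2]$ the function $a\mapsto f(a)+f'(a)(1-a)-f(1)$ decreases strictly from $+\infty$ to a negative value. Let $a$ be its zero, and let $T$ be the tangent to $f$ at $a$. Then $T\ge f$ on $[0,1]$, with equality only at $a$ and $1$.

The function equal to $f$ on $[0,a]$ and to $T$ on $[a,1]$ is a concave majorant of $f$. Hence $Ef(U)-f(EU)\le0$ if $EU\le a$. If $EU>a$, then $Ef(U)-f(EU)\le(T-f)(EU)$, with equality exactly when $U\in\{a,1\}$. On $[a,1]$ the function $T-f$ has a unique maximum point $\mu$, given by $f'(\mu)=f'(a)$ and $\mu>\lambda/2$. So the maximizer $U_\lambda$ is unique in law. It takes the values $a$ and $1$ and has mean $\mu$.

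Laws on $[0,1]$ form a weakly compact set, on which $\operatorname{Var}$ and $\operatorname{Ent}$ are continuous. By uniqueness, $\operatorname{Ent}U_\lambda$ is continuous in $\lambda$, with limits $x_*$ at $0$ and $0$ at $2$. Thus every $x\in(0,x_*)$ equals $\operatorname{Ent}U_\lambda$ for some $\lambda$. If $\operatorname{Ent}U\le x$, then $\operatorname{Var}U\le\phi(\lambda)+\lambda x=\operatorname{Var}U_\lambda$. This proves (b), and it shows that $F(x)=\phi(\lambda)+\lambda x$.

It follows that $F(x)=\min_{0\le\lambda\le2}(\phi(\lambda)+\lambda x)$ for all $x\ge0$. So $F$ is concave, continuous and at most $2x$. If $U$ is uniform on $\{1-2t,1\}$, then $\operatorname{Var}U/\operatorname{Ent}U\to2$ as $t\to0$. Together with the case $\lambda=0$, this proves (a).

For (c) fix $w$, and note that $E\psi(U,w)=\operatorname{Ent}U+\psi(EU,w)\ge\operatorname{Ent}U$. The expectation of $(U-y)^2-\lambda\psi(U,w)$ is convex in $y\in[0,1]$, affine in the law of $U$, and continuous in both. The minimax theorem [25] gives
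$$\min_y\max_u\big[(u-y)^2-\lambda\psi(u,w)\big]=\max_U\big[\operatorname{Var}U-\lambda E\psi(U,w)\big]\le\phi(\lambda)=F(x)-\lambda x.$$
The minimizer $y(w)$ is unique by strict convexity, and hence continuous in $w$. $\square$

### 5.2 Proof of Lemma 2.2

Let $X'$ be a draw from the posterior, conditionally independent of $X$ given $A$. The Bayes risk equals
$$E\|w(X)\|^2-E\langle w(X),w(X')\rangle\ \ge\ c-\delta c-2c\,P(X'\in\mathcal N(X)).$$
It remains to show that the last probability tends to zero.

Let $P_0$ be the law under which the $A_j$ are independent Bernoulli$(p_0)$. Let $\ell_x$ be the density with respect to $P_0$ of $A$ given $X=x$, and let $\bar\ell=\int\ell_x\,\pi(dx)$. The triple $(X,X',A)$ has density $\ell_x\ell_{x'}/\bar\ell$ with respect to $\pi\otimes\pi\otimes P_0$. Therefore
$$P\big(X'\in\mathcal N(X),\ \ell_{X'}\le t\big)\le t\kappa\iint\frac{\ell_x}{\bar\ell}\,\pi(dx)\,dP_0=t\kappa.$$
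Take $t=\kappa^{-(1-\gamma/2)}$, so that $t\kappa\to0$. The pairs $(X',A)$ and $(X,A)$ have the same law, so it suffices to show that $P(\ell_X>t)\to0$.

Given $X=x$, the variable $\log\ell_x$ is a sum of independent terms, and its mean is at most $(1-\gamma)\log(1/\kappa)$. The $j$th term has variance $p_j(1-p_j)(\operatorname{logit}p_j-\operatorname{logit}p_0)^2$. By (1) and the assumption on the ratios, this is $O(\mathrm{kl}(p_j,p_0))$. The total variance is thus $O(\log(1/\kappa))$, and Chebyshev's inequality completes the proof. $\square$

### 5.3 Proof of Theorem 2.1

**Step 1: a reduction.** Let $\zeta$ have a fixed two-point law with mean $0$ and variance $1$. Suppose that both values of $p_0+\sigma\zeta$ lie in $[0,\rho]$ and satisfy the ratio condition of Lemma 2.2. Suppose also that
$$\limsup\frac{n\,E\,\mathrm{kl}(p_0+\sigma\zeta,p_0)}{2\log k}<1.\tag{5}$$
We claim that $R^B\ge(1-o(1))\sigma^2$.

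Put $m=\lceil\log^2k\rceil$, $K=\lfloor(k-1)/(2m+1)\rfloor$ and $n_0=\lfloor n/(2m+1)\rfloor$. Then $\log K\sim\log k=o(m)$ and $n_0\to\infty$. Draw a $K\times m$ array $(\zeta_{cj})$ of independent copies of $\zeta$. By Hoeffding's inequality and a union bound, we can fix a realization with two properties:

- uniformly over the rows, the frequencies of the two values converge to their probabilities;
- $\max_{c\ne c'}\big|\sum_j\zeta_{cj}\zeta_{c'j}\big|=o(m)$.

Form $2m+1$ groups of $n_0$ vertices, indexed modulo $2m+1$. The remaining vertices form one block. A vertex $i$ in group $t$ receives the label $(t,X_i)$, where the $X_i$ are independent and uniform on $\{1,\dots,K\}$. At most $k$ labels are used. Set
$$Q_{(t,c),(t+j,c')}=Q_{(t+j,c'),(t,c)}=p_0+\sigma\zeta_{cj}\qquad(1\le j\le m),$$
and let all other entries equal $p_0$. This is consistent, since for two different groups exactly one of the two differences lies in $\{1,\dots,m\}$.

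Say that a vertex in group $t$ *owns* the $mn_0\le n/2$ pairs which join it to the groups $t+1,\dots,t+m$. The edge probabilities of the pairs owned by $i$ depend only on $X_i$, and no other edge probability depends on $X_i$. The Bayes problem thus splits into independent problems, one for each vertex in a group.

Apply Lemma 2.2 to each of them, with $\mathcal N(c)=\{c\}$ and $\kappa=1/K$. Let $w$ be the vector of the differences $\theta_e-p_0$ on the owned pairs. Then $\|w\|^2\sim mn_0\sigma^2$ and $\delta=o(1)$, and (5) gives the information condition. Each vertex contributes at least $(1-o(1))mn_0\sigma^2$. The total number of owned pairs is $(2m+1)mn_0^2\sim N$, which proves the claim.

**Step 2: the effect sizes.** We may assume $x_n\to x\in[0,\infty]$. Suppose first that $x=0$. Fix $\varepsilon>0$ and put
$$p_0=(1-\varepsilon)\min(\rho,\tfrac12),\qquad v_0=p_0(1-p_0)\ge(1-\varepsilon)v.\tag{6}$$
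Take $\zeta=\pm1$ and $\sigma^2=4(1-\varepsilon)v_0(\log k)/n$. Then $\sigma=o(\rho)$, and by (1) the quotient in (5) tends to $1-\varepsilon$. Since $\sigma^2\ge2(1-\varepsilon)^2\rho^2x_n$, the result follows as $\varepsilon\to0$.

If $x>0$, then $\rho\to0$. Fix $0<x'<\min(x,x_*)$ and take $U$ from Lemma 2.1(b) with $\operatorname{Ent}U=x'$. Choose $p_0$, $\sigma$ and $\zeta$ so that $p_0+\sigma\zeta=\rho U$. Then $E\,\mathrm{kl}(\rho U,p_0)\sim\rho x'$, so the quotient in (5) tends to $x'/x<1$. Also $\sigma^2=\rho^2F(x')$. Let $x'$ increase to $\min(x,x_*)$. $\square$

### 5.4 Proof of Theorem 2.2

Independently for each $e$, replace $A_e$ with probability $\varepsilon$ by a new Bernoulli$(\rho/2)$ variable. The resulting variables $A'_e$ are independent with mean vector $\theta'=\theta^\varepsilon$. On $I$ we have $\varepsilon\rho/4\le t(1-t)\le\rho$, so (1) gives
$$\frac{\|\theta'-f\|^2}{2\rho}\le\mathcal K(\theta',f)\le\frac{2\|\theta'-f\|^2}{\varepsilon\rho}\qquad(f\in I^{\mathcal E}).\tag{7}$$

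Fix $m$ and $g$, and put $b=\|\theta-g\|$. We may assume $b\le\rho\sqrt N$, since otherwise $g$ can be replaced by $0$. Write
$$\Delta=H_m+2D_m\log\frac1\varepsilon+\log(2nM),\qquad B=\frac{24b^2}{\varepsilon\rho}+\frac n2 .$$
The estimator below does not depend on $\theta$, $m$ or $g$.

**Step 1: a prior around a preliminary estimate.** Let $R_0=\sqrt{n\rho}$ and $\eta=\varepsilon^2$. Fix a finite $R_0$-net of $I^{\mathcal E}$. For $f\in I^{\mathcal E}$ let $\tilde f$ be a nearest point of this net, with ties broken in a fixed order.

Define a prior $\pi_f$, depending only on $\tilde f$, as follows. Choose $m'\le M$ and $j\le2n$ uniformly. Take a fixed cover of
$$\{h^\varepsilon:\ h\in\Theta_{m'},\ \|h^\varepsilon-\tilde f\|\le jR_0\}$$
by at least one and at most $e^{H_{m'}}\eta^{-D_{m'}}$ balls of radius $\eta jR_0$. Choose one of the centres uniformly and project it onto $I^{\mathcal E}$.

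Now consider $m'=m$ and $j=\lfloor(\|\theta'-f\|+b)/R_0\rfloor+2$, which is at most $\sqrt{2n}+2\le2n$. The set above then contains $g^\varepsilon$. Hence $\pi_f$ has an atom $\gamma$ of mass at least $e^{-\Delta}$ with
$$\|\theta'-\gamma\|\le b+\eta jR_0\le2b+\eta\|\theta'-f\|+2\eta R_0 .$$
By (7) and $\varepsilon\le1/12$,
$$\mathcal K(\theta',\gamma)\le\frac{24b^2}{\varepsilon\rho}+12\varepsilon^3\mathcal K(\theta',f)+24\varepsilon^3n\le B+\varepsilon^2\mathcal K(\theta',f).\tag{8}$$

**Step 2: one update.** Attach independent uniform times $T_e\in[0,1]$ to the pairs. Let $\mathcal D_t$ be the list of the triples $(e,T_e,A'_e)$ with $T_e\le t$. Let $0\le s<t\le1$, and let $f=f(\mathcal D_s)$ be an estimator with values in $I^{\mathcal E}$. We construct an estimator $f^+=f^+(\mathcal D_t)$ with values in $I^{\mathcal E}$ such that
$$E\,\mathcal K(\theta',f^+)\le\frac{\Delta}{t-s}+\frac{B+\varepsilon^2E\,\mathcal K(\theta',f)}{1-s}.\tag{9}$$

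For a pair $e$ and $u\in(s,t]$, delete $e$ from the data. Evaluate $f$ on the remaining triples with times at most $s$, and form the corresponding prior. Let $q_e(u)$ be the posterior mean of coordinate $e$ given the remaining observations with times in $(s,u)$. Define
$$f^+_e=\frac1{t-s}\int_s^tq_e(u)\,du.$$
The function $q_e(\cdot)$ is independent of $T_e$. By convexity of $\mathrm{kl}$,
$$(t-s)\,E\,\mathcal K(\theta',f^+)\le E\sum_{e:\,s<T_e\le t}\mathrm{kl}\big(\theta'_e,q_e(T_e)\big).\tag{10}$$

If $T_e>s$, deleting $e$ does not change $\mathcal D_s$. So the numbers $q_e(T_e)$ in (10) are the successive predictive probabilities of a single mixture, namely the one with prior $\pi_{f(\mathcal D_s)}$.

Condition on $\mathcal D_s$ and on all the times. By the chain rule, the expectation of the sum in (10) is the divergence of the true law of the new observations from this mixture. The mixture is at least $e^{-\Delta}$ times the product law with mean $\gamma$. The divergence is therefore at most
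$$\Delta+\sum_{e:\,s<T_e\le t}\mathrm{kl}(\theta'_e,\gamma_e).$$
Given $\mathcal D_s$, the atom $\gamma$ is fixed, and each pair enters this sum with probability at most $(t-s)/(1-s)$. Together with (8) this proves (9).

**Step 3: iteration.** Choose $J\ge1$ with $4^J\ge N$. Put $t_0=0$, $t_i=\varepsilon2^{i-J}$ for $1\le i\le J$, and $t_{J+1}=1$. Start from the constant vector $f^{(0)}=\rho/2$, and obtain $f^{(i)}$ from $f^{(i-1)}$ by Step 2 on $(t_{i-1},t_i]$. Let $K_i=E\,\mathcal K(\theta',f^{(i)})$.

By (7), $K_0\le N/\varepsilon$. For $1\le i\le J$, inequality (9) gives
$$K_i\le\frac{2^{J-i+1}\Delta}{\varepsilon}+2B+\frac{K_{i-1}}4 .$$
Since $\Delta\ge1$, it follows that $K_J\le4\Delta/\varepsilon+3B+1/\varepsilon\le5\Delta/\varepsilon+3B$. The last update yields
$$K_{J+1}\le\frac{(1+5\varepsilon)\Delta+(1+3\varepsilon^2)B}{1-\varepsilon}\le(1+7\varepsilon)\Delta+2B.$$
This is (2) for $\hat q=f^{(J+1)}$. $\square$

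### 5.5 Proof of Theorem 2.4

**Lower bound.** Fix known labels with all blocks of size at least $\lfloor n/k\rfloor$. Take $p_0$ and $v_0$ from (6). Give the off-diagonal entries of $Q$ independent smooth priors on $[p_0,\min(\rho,\frac12)]$, with densities vanishing at the endpoints and Fisher information at most $C/(\varepsilon\rho)^2$.

The van Trees inequality [11] bounds a Bayes risk from below by the reciprocal of the mean Fisher information plus the information of the prior. An entry of $Q$ shared by $M$ pairs thus contributes at least
$$\frac{M}{M/v_0+C/(\varepsilon\rho)^2}$$
to the total squared error. This is $(1-o(1))v_0$, because $M\rho\to\infty$. There are $k(k-1)/2$ such entries. Divide by $N$ and let $\varepsilon\to0$.

**Upper bound.** Put each pair into a validation set $S$ independently with probability $\varepsilon$. Let $\|\cdot\|_S$ denote the norm restricted to $S$. For each labelling $z$ define $\gamma^z\in\mathcal B_k$ as follows. If a pair of blocks has $M'$ pairs outside $S$, and $Y$ of them are edges, its value is $\min\{\rho,(Y+\rho/2)/(M'+1)\}$.

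Let $z^*$ be the true labelling. Since $\rho^2/4\le v$, each value of $\gamma^{z^*}$ has mean squared error at most $v/(M'+1)$, given $S$. Suppose $e$ belongs to a pair of blocks with $M$ pairs. Given $e\in S$, the count $M'$ is binomial with parameters $M-1$ and $1-\varepsilon$, so the mean of $1/(M'+1)$ is at most $1/(M(1-\varepsilon))$. With $a_*=\|\gamma^{z^*}-\theta\|_S$ this gives
$$Ea_*^2\le\frac{\varepsilon v}{1-\varepsilon}\cdot\frac{k(k+1)}2 .$$

Let $\hat z$ minimize $\|A-\gamma^z\|_S$, and put $a=\|\gamma^{\hat z}-\theta\|_S$. Condition on $S$ and on the data outside $S$. By Bernstein's inequality and a union bound, there is a random $t\ge0$ with $Et\le n\log k+1$ such that, for all $z$,
$$\langle A-\theta,\gamma^z-\gamma^{z^*}\rangle_S\le\sqrt{2\rho t}\,\|\gamma^z-\gamma^{z^*}\|_S+\rho t .$$
The definition of $\hat z$ gives $a^2\le a_*^2+2\sqrt{2\rho t}\,(a+a_*)+2\rho t$, and so $a\le a_*+3\sqrt{2\rho t}$.

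Finally, with the graph held fixed, let $\hat\theta_e$ be the average of $\gamma_e^{\hat z}$ over $S$ conditioned on $e\in S$. Jensen's inequality and $n\log k=o(k^2)$ give
$$E\|\hat\theta-\theta\|^2\le\frac{Ea^2}{\varepsilon}\le(1+o(1))\frac{vk^2}{2(1-\varepsilon)} .$$
Divide by $N$ and let $\varepsilon\to0$. $\square$

### 5.6 Proof of Lemma 3.1

**Step 1: the graphon.** By the Rudin–Shapiro theorem [24], there are signs $\omega_l$ such that $|\sum_{l=1}^r\omega_le^{2\pi ilt}|\le5\sqrt r$ for all $r$ and all real $t$. Put
$$S(t)=\sqrt{2/r}\,\sum_{l=1}^r\omega_l\cos(2\pi lt),\qquad \chi(t)=\frac1r\sum_{l=1}^r\cos(2\pi lt).$$
Then $|S|\le8$ and $\int_0^1S(t-u)S(t'-u)\,du=\chi(t-t')$. Moreover $\chi(0)=1$ and
$$|\chi(t)|\le\min\Big\{1,\ \frac1{2r\operatorname{dist}(t,\mathbb Z)}\Big\}.$$
Extend $S$ and $\chi$ to $\mathbb R^d$ by taking products over the coordinates.

Fix a real trigonometric polynomial $g$ of period one with $\int_0^1g^2=1$ and $|g|\le\varepsilon$ on $[\varepsilon,1]$. Fix an integer $M>2\deg g$. With $p_0$ and $v_0$ from (6), define
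$$f(x,y)=g(y_1)\,S(x-My),\qquad h(x,y)=f(x,y)+f(y,x),$$
$$\rho W=p_0+\sigma h,\qquad \sigma^2=2(1-5\varepsilon)\,v_0\,d\,\frac{\log r}{n}.$$
Since $h$ is bounded and $\sigma=o(\rho)$, the function $W$ takes values in $[0,1]$ for large $n$, and (a) holds.

**Step 2: inner products.** The frequencies of $g^2$ are smaller than $M$ in absolute value. Those of $y\mapsto S(x-My)S(x'-My)$ are multiples of $M$. Hence, in $L^2([0,1]^d)$,
$$\langle f(x,\cdot),f(x',\cdot)\rangle=\chi(x-x').$$
Let $\mathcal X=\{x\in[0,1]^d:x_1>\varepsilon\}$ and $h^\circ(x,y)=h(x,y)1\{y\notin\mathcal X\}$. For $x\in\mathcal X$, both $f(\cdot,x)$ and $f(x,\cdot)1_{\mathcal X}$ have norm at most $\varepsilon$. So for $x,x'\in\mathcal X$,
$$\|h(x,\cdot)\|_2\le1+\varepsilon,\qquad\big|\langle h^\circ(x,\cdot),h^\circ(x',\cdot)\rangle-\chi(x-x')\big|\le5\varepsilon .$$

Fix a vertex $i$. The function $h$ is bounded and $O(r)$-Lipschitz in $x$, and $\log r=o(n)$. Apply Hoeffding's inequality on a grid of $O(r^{2d})$ pairs $(x,x')$. With probability tending to one, for all $x,x'\in\mathcal X$,
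$$\frac1n\sum_{j\ne i}h(x,\xi_j)^2\le1+4\varepsilon,\qquad\Big|\frac1n\sum_{j\ne i}h^\circ(x,\xi_j)h^\circ(x',\xi_j)-\chi(x-x')\Big|\le6\varepsilon.\tag{11}$$

**Step 3: the Bayes risk.** Reveal to the oracle all $\xi_j$ with $j\ne i$, and whether $\xi_i\in\mathcal X$. This can only lower its risk. Suppose that (11) holds and that $\xi_i\in\mathcal X$. Then $X=\xi_i$ is uniform on $\mathcal X$, and only the variables $A_{ij}$ carry information about it. By (1) and (11),
$$\sum_{j\ne i}\mathrm{kl}\big(p_0+\sigma h(x,\xi_j),p_0\big)\le(1+o(1))\frac{(1+4\varepsilon)n\sigma^2}{2v_0}\le(1-\varepsilon+o(1))\,d\log r .$$

Let $\mathcal N(x)$ be the set of $x'$ with $\operatorname{dist}(x_l-x'_l,\mathbb Z)\le1/(2r\varepsilon)$ for all $l$. Its probability is at most $\kappa=(r\varepsilon)^{-d}/(1-\varepsilon)$, and $\log(1/\kappa)\sim d\log r$. Outside $\mathcal N(x)$ we have $|\chi(x-x')|\le\varepsilon$.

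Put $w(x)=(\sigma h^\circ(x,\xi_j))_{j\ne i}$. By (11), Lemma 2.2 applies with $c=(1-6\varepsilon)n\sigma^2$ and $\delta c=7\varepsilon n\sigma^2$. The expected squared error on the pairs $\{i,j\}$ with $\xi_j\notin\mathcal X$ is therefore at least $(1-13\varepsilon-o(1))n\sigma^2$.

Now sum over $i$. A pair with exactly one position in $\mathcal X$ is counted once, and $P(\xi_i\in\mathcal X)=1-\varepsilon$. After division by $N$, the risk is at least $2(1-\varepsilon)(1-13\varepsilon-o(1))\sigma^2$. This implies (b). $\square$

### 5.7 Proof of Lemma 3.2

We write $\|\cdot\|_F$ for the Frobenius norm. Suppose that the off-diagonal parts of two admissible matrices $G$ and $G_0$ lie in a ball of radius $R\ge\sqrt{n\rho}$. Then
$$\|G-G_0\|_F^2\le8R^2+16n\rho^2\le25R^2.\tag{12}$$

**Part (a).** We adapt the covering of low-rank matrices in [3]. Fix one of the $k^n$ labellings, and fix a matrix $G_0$ in the ball with this labelling. Let $G$ be another one.

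On each block, the coordinates of the vectors $\varphi_i$ of $G$ and $G_0$ span a space of dimension at most $2s$. Choose orthonormal bases of these spaces and pad them with zero columns. This gives a block diagonal $n\times2sk$ matrix $U$ of operator norm at most one such that $G-G_0=UCU^T$. By (12) we can take $\|C\|_F\le5R$.

The matrices $U$ and $C$ range over balls in normed spaces of dimensions $2sn$ and $4s^2k^2$. Take nets of relative precision $\eta/15$ inside these balls. They approximate $UCU^T$ within $\eta R$, and the number of pairs of net points is at most $(45/\eta)^{2sn+4s^2k^2}$. Since $45/\eta\le\eta^{-7}$, part (a) follows.

Part (b) needs a bound for polynomial curves. Its proof is a Gaussian version of Crofton's formula.

**Lemma 5.1.** *Let $\Gamma$ be a polynomial curve of degree less than $r$ in a Euclidean space, and let $0<\tau\le1$. If $M$ points of $\Gamma$ lie in a unit ball and have mutual distances at least $\tau$, then $M\le Cr\sqrt{\log(er)}/\tau^2$ for an absolute constant $C$.*

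**Proof.** Move the centre of the ball to the origin, and order the points $y_1,\dots,y_M$ by their parameter. Let $Z$ be a standard Gaussian vector. The polynomial $\langle Z,\Gamma(\cdot)\rangle$ crosses each level at most $r$ times. Therefore
$$\sum_{j<M}|\langle Z,y_{j+1}-y_j\rangle|\le2r\max_j|\langle Z,y_j\rangle| .$$
Taking expectations gives $(M-1)\tau\sqrt{2/\pi}\le2r\sqrt{2\log(2M)}$. Hence $M\le C(r/\tau)\sqrt{\log(er/\tau)}$, which implies the claim. $\square$

**Part (b).** Put $\tau=\eta/13$, and fix $G_0$ in the ball. Let $G$ be another matrix in the ball, with polynomial $P$ and positions $\xi$. The difference has rank at most $2r$. So $G-G_0=U\Lambda U^T$, where $\Lambda$ is diagonal and $U$ is an $n\times2r$ matrix whose nonzero columns are orthonormal. Put
$$V=U\Lambda=GU-G_0U,\qquad Z=G_0U,\qquad\Gamma(x)=\rho\sum_jP(x,\xi_j)U_j ,$$
where a subscript denotes a row. Then $V_i=\Gamma(\xi_i)-Z_i$, and $\|V\|_F\le5R$ by (12).

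The curve $\Gamma$ has degree less than $r$, and the columns of $Z$ lie in the range of $G_0$. So the triple $(\Lambda,\Gamma,Z)$ lies in a fixed linear space of dimension at most $6r^2$. On this space use the norm
$$\max\Big\{\|\Lambda\|_F,\ \sqrt n\sup_{0\le x\le1}\|\Gamma(x)\|,\ \|Z\|_F\Big\}.$$
Our triples have norm at most $4n\rho\le4\sqrt n\,R$. They can thus be divided into at most $(1+16\sqrt n/\tau)^{6r^2}$ classes of diameter at most $\tau R$.

Fix a class and a representative $(\Lambda^*,\Gamma^*,Z^*)$. For $G$ in this class put $V_i^*=\Gamma^*(\xi_i)-Z_i^*$. Then $\|V-V^*\|_F\le2\tau R$ and $\|V^*\|_F\le6R$. By the Cauchy–Schwarz inequality, the integers $l_i=\lfloor\sqrt n\,\|V_i^*\|/R\rfloor+1$ have sum at most $7n$. So there are at most $2^{7n}$ choices for them, and $\prod_il_i\le7^n$.

Given $l_i$, the point $\Gamma^*(\xi_i)$ lies in the ball of radius $l_iR/\sqrt n$ around $Z_i^*$. By Lemma 5.1, the part of the curve in this ball can be divided into at most $Cr\sqrt{\log(er)}\,(l_i/\tau)^2$ cells of diameter at most $2\tau R/\sqrt n$.

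Record the class, the integers $l_i$ and the $n$ cells. The number of possible records is at most
$$(1+16\sqrt n/\tau)^{6r^2}\;2^{7n}\;\big(Cr\sqrt{\log(er)}\big)^n\,(7/\tau)^{2n},$$
which is at most $e^H\eta^{-D}$ for the stated $H$ and $D$.

If $G$ and $\tilde G$ have the same record, then $\|V-\tilde V\|_F\le6\tau R$ and $\|\Lambda-\tilde\Lambda\|_F\le\tau R$. The identity
$$G-\tilde G=(V-\tilde V)U^T+\tilde U(V-\tilde V)^T+\tilde U(\tilde\Lambda-\Lambda)U^T$$
gives $\|G-\tilde G\|_F\le13\tau R=\eta R$. Choosing one matrix for each record yields the required cover. $\square$

## References

[1] Barron, A. R. (1987). Are Bayes rules consistent in information? In *Open Problems in Communication and Computation*. Springer.

[2] Birgé, L. (1983). Approximation dans les espaces métriques et théorie de l'estimation. *Z. Wahrsch. Verw. Gebiete* 65.

[3] Candès, E. J. and Plan, Y. (2011). Tight oracle inequalities for low-rank matrix recovery from a minimal number of noisy random measurements. *IEEE Trans. Inform. Theory* 57.

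[4] Catoni, O. (2004). *Statistical Learning Theory and Stochastic Optimization*. Springer.

[5] Chatterjee, S. (2015). Matrix estimation by universal singular value thresholding. *Ann. Statist.* 43.

[6] Donoho, D. L., Johnstone, I. M., Hoch, J. C. and Stern, A. S. (1992). Maximum entropy and the nearly black object. *J. Roy. Statist. Soc. Ser. B* 54.

[7] Frommlet, F., Chakrabarti, A., Murawska, M. and Bogdan, M. (2010). Asymptotic Bayes optimality under sparsity for generally distributed effect sizes under the alternative. arXiv:1005.4753.

[8] Gao, C., Lu, Y., Ma, Z. and Zhou, H. H. (2016). Optimal estimation and completion of matrices with biclustering structures. *J. Mach. Learn. Res.* 17.

[9] Gao, C., Lu, Y. and Zhou, H. H. (2015). Rate-optimal graphon estimation. *Ann. Statist.* 43.

[10] Gao, C. and Ma, Z. (2021). Minimax rates in network analysis: graphon estimation, community detection and hypothesis testing. *Statist. Sci.* 36.

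[11] Gill, R. D. and Levit, B. Y. (1995). Applications of the van Trees inequality: a Bayesian Cramér–Rao bound. *Bernoulli* 1.

[12] Guo, Y., Ghosh, S., Weng, H. and Maleki, A. (2024). A note on the minimax risk of sparse linear regression. arXiv:2405.05344.

[13] Klopp, O., Tsybakov, A. B. and Verzelen, N. (2017). Oracle inequalities for network models and sparse graphon estimation. *Ann. Statist.* 45.

[14] Le Cam, L. (1973). Convergence of estimates under dimensionality restrictions. *Ann. Statist.* 1.

[15] Lee, C. and Wang, M. (2021). Statistical and computational efficiency for smooth tensor estimation with unknown permutations. arXiv:2111.04681.

[16] Luo, Y. and Gao, C. (2024). Computational lower bounds for graphon estimation via low-degree polynomials. *Ann. Statist.* 52.

[17] McMillan, A. and Smith, A. (2018). When is nontrivial estimation possible for graphons and stochastic block models? *Inf. Inference* 7.

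[18] Méasson, C., Montanari, A. and Urbanke, R. (2008). Maxwell construction: the hidden bridge between iterative and maximum a posteriori decoding. *IEEE Trans. Inform. Theory* 54.

[20] Neykov, M. (2023). On the minimax rate of the Gaussian sequence model under bounded convex constraints. *IEEE Trans. Inform. Theory* 69.

[21] Niles-Weed, J. and Zadik, I. (2020). The all-or-nothing phenomenon in sparse tensor PCA. *Adv. Neural Inf. Process. Syst.* 33.

[22] Polyanskiy, Y., Poor, H. V. and Verdú, S. (2010). Channel coding rate in the finite blocklength regime. *IEEE Trans. Inform. Theory* 56.

[23] Reeves, G., Xu, J. and Zadik, I. (2019). The all-or-nothing phenomenon in sparse linear regression. arXiv:1903.05046.

[24] Rudin, W. (1959). Some theorems on Fourier coefficients. *Proc. Amer. Math. Soc.* 10.

[25] Sion, M. (1958). On general minimax theorems. *Pacific J. Math.* 8.

[28] Wolfe, P. J. and Olhede, S. C. (2013). Nonparametric graphon estimation. arXiv:1309.5936.

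[29] Wolfowitz, J. (1957). The coding of messages subject to chance errors. *Illinois J. Math.* 1.

[30] Xu, J. (2018). Rates of convergence of spectral methods for graphon estimation. *Proc. 35th Int. Conf. Mach. Learn.*

[31] Yang, Y. and Barron, A. (1999). Information-theoretic determination of minimax rates of convergence. *Ann. Statist.* 27.
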